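\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate,tikz}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathbf{m}}

\title[A well-quasi-ordered class that is not better-quasi-ordered]{A simple well-quasi-ordered class that is not better-quasi-ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hereditary class of finite graphs is \emph{well-quasi-ordered} if it has no infinite antichain under the induced subgraph relation. Two long-standing questions of Pouzet ask whether such a class must be better-quasi-ordered, and whether its number of $n$-vertex members must be at most exponential in $n$.

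We answer both questions in the negative with one explicit class of bipartite graphs. The class is well-quasi-ordered, and yet: (a) it has infinitely many pairwise incomparable hereditary subclasses, so it is not better-quasi-ordered; (b) it grows superexponentially, so it has unbounded twin-width; and (c) \textsc{Dominating Set} is NP-complete on it. By changing the parameters, the growth can be made to exceed any given function of the form $n^{o(n)}$.

The construction has a spacing of layers like that of the layered-wheel-like graphs of Chudnovsky, Fischer, Hajebi, Spirkl and Walczak. It strengthens the theorem of Lozin, Razgon and Zamaraev that well-quasi-ordering does not imply bounded clique-width.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}

An \emph{embedding} of a graph $H$ in a graph $G$ is an isomorphism from $H$ to an induced subgraph of $G$. We write $H\leq G$ if one exists. A class of finite graphs is \emph{hereditary} if it is closed under taking induced subgraphs. The \emph{age} of a possibly infinite graph $G$ is the hereditary class of all finite graphs that embed in $G$.

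A quasi-order is a \emph{well-quasi-order} (\emph{wqo}) if every infinite sequence $q_1,q_2,\ldots$ in it has $q_i\leq q_j$ for some $i<j$. Rado \cite{Rado} found a wqo whose downward closed subsets are not wqo by inclusion. To exclude such behavior, Nash-Williams \cite{NW} introduced the stronger notion of a \emph{better-quasi-order} (\emph{bqo}). We will only need the following instance of his definition, in which the barrier consists of all pairs of positive integers:
\begin{equation}\label{eq:bqo}
\text{in a bqo, every array } (q_{i,j})_{1\leq i<j} \text{ has } q_{i,j}\leq q_{j,k} \text{ for some } i<j<k.
\end{equation}

Rado's order was built for the purpose, and the well-quasi-orders that occur in combinatorics tend to be bqo; trees \cite{NW} and series-parallel orders \cite{Thomasse} are examples. Pouzet asked whether this is a theorem for hereditary classes of finite relational structures. For graphs, his question reads as follows.

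\begin{question}[Pouzet; see \cite{Pouzet-survey}]\label{q:bqo}
Is every hereditary wqo class of finite graphs bqo?
\end{question}

A second question concerns enumeration. The \emph{profile} of a class is the function that counts its $n$-vertex members up to isomorphism.

\begin{question}[Pouzet; see \cite{Pouzet-profile,Pouzet-survey}]\label{q:profile}
If the age of a graph is wqo, is its profile bounded by $c^n$ for some constant $c$?
\end{question}

Daligault, Rao and Thomass\'e \cite{DRT} asked whether every hereditary wqo class has bounded clique-width. This would have answered Question~\ref{q:profile} positively. By \cite{CMR}, it would also have made problems such as \textsc{Dominating Set} polynomial-time solvable on every such class. Their question was settled by the result closest to ours.

\begin{theorem}[Lozin, Razgon, Zamaraev \cite{LRZ}]\label{thm:LRZ}
There is a hereditary wqo class of unbounded clique-width.
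\end{theorem}

Their class consists of the \emph{power graphs} and their induced subgraphs. A power graph is a path on $1,\ldots,n$ in which the integers of each fixed $2$-adic valuation are made into a clique. Theorem~\ref{thm:LRZ} does not decide whether the enumerative and algorithmic consequences of bounded clique-width still hold. Nor does it decide whether wqo bounds the more general parameter twin-width \cite{tww}. We show that all three statements fail, and that the answer to Question~\ref{q:bqo} is negative too.

\begin{theorem}\label{main}
There is a countable bipartite graph whose age $\cG$ satisfies the following.
\begin{enumerate}[{\rm (i)}]
\item\label{main-wqo} $\cG$ is wqo.
\item\label{main-min} Every proper hereditary subclass of $\cG$ has bounded clique-width.
\item\label{main-bqo} $\cG$ has infinitely many hereditary subclasses, none of which contains another, and $\cG$ is not bqo.
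\item\label{main-profile} The profile of $\cG$ is at least $2^{n(\log n)^{1/5}}$ for all large $n$. In particular, $\cG$ has unbounded twin-width.
\item\label{main-np} \textsc{Dominating Set} is NP-complete on $\cG$.
\end{enumerate}
\end{theorem}

To our knowledge, no hereditary wqo class was known to have any one of properties (\ref{main-bqo}), (\ref{main-profile}) and (\ref{main-np}). If we give up explicitness, the bound in (\ref{main-profile}) can be replaced by any function of the form $n^{o(n)}$; see Theorem~\ref{stronger}.

Our construction resembles the layered-wheel-like graph of Chudnovsky, Fischer, Hajebi, Spirkl and Walczak \cite{CFHSW}. Each of its layers attaches to the bottom path at the odd multiples of one power of two. This spacing has two effects. A long stretch of the path meets all the finely spaced layers, while a short stretch contains at most one attachment from all the coarsely spaced layers together. In \cite{CFHSW}, the spacing gives a large complete minor while keeping the vertices of high degree far apart.

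We observe that both effects survive when each layer is split periodically into many \emph{cells}, however fast the number of cells grows from layer to layer. We make every cell a complete bipartite graph, so that deleting vertices does not break it into further pieces. We also work in base three, so that every cell has vertices of both parities. The Chinese remainder theorem then lets a short stretch of the path join any prescribed cells from different layers. This is what produces (\ref{main-profile}) and (\ref{main-np}).

The same spacing underlies the power graphs, and our proof of (\ref{main-wqo}) follows the strategy of \cite{LRZ}: a long piece of the path contains every small member of the class, and short pieces are handled by Higman's lemma. The analogue of (\ref{main-min}) for power graphs is also known; see \cite{LRZ,DS}. The new ingredients are the cells and the arguments of Sections~\ref{sec:bqo}--\ref{sec:np}.

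\subsection{Definitions and notation}

We use $\N$ for the positive integers and $\N_0$ for $\N\cup\{0\}$. Logarithms are to base two. An \emph{interval} is a set $[a,b]=\{a,a+1,\ldots,b\}\subseteq\N$, and its \emph{ends} are $a$ and $b$. A \emph{run} of a finite set $X\subseteq\N$ is a maximal interval contained in $X$. The subgraph of $G$ induced by $X$ is written $G[X]$.

The \emph{clique-width} of a graph is the least number of labels needed to build it from single labelled vertices with three operations: taking a disjoint union; changing every occurrence of one label to another; and \emph{joining} two distinct labels, that is, adding all edges between the vertices that carry them. We will not need the definition of twin-width.

A set of vertices is \emph{dominating} if every vertex outside it has a neighbor in it. Given a graph and an integer $K$, \textsc{Dominating Set} asks whether there is a dominating set of size at most $K$.

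\section{The main construction}\label{sec:construction}

Call a sequence $\m=(m_1,m_2,\ldots)$ \emph{admissible} if $1<m_1<m_2<\cdots$ and the $m_j$ are pairwise coprime and coprime to $6$. In particular, $m_j\geq 5$ for all $j$. Our main example is
\begin{equation}\label{eq:fermat}
m_j=2^{4^j}+1.
\end{equation}
This sequence is admissible because the Fermat numbers $2^{2^r}+1$, for $r\geq 0$, are odd and pairwise coprime, and the first of them is $3$.

\begin{construction}\label{con}
For an admissible sequence $\m$, define a graph $G_\m$ with vertex set $\N$ as follows.
\begin{enumerate}[{\rm (i)}]
\item The \emph{layer} of $x$ is the largest $j\geq 0$ such that $3^j$ divides $x$. Vertices of layer $0$ are \emph{small}, and all other vertices are \emph{big}.
\item For $j\geq 1$, the vertices of layer $j$ are partitioned into $m_j$ \emph{cells} according to their residues modulo $m_j$.
\item Two vertices are adjacent if they are consecutive integers, or if they lie in the same cell and have different parities.
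\end{enumerate}
Let $\cG_\m$ be the age of $G_\m$.
\end{construction}

Figure~\ref{fig} shows an initial part of such a graph. Until the end of Section~\ref{sec:profile}, we fix an admissible sequence $\m$ and write $G=G_\m$. For $h\in\N$, put
\[N_h=2\cdot 3^h\cdot m_1\cdots m_{h-1}.\]
For a big vertex $x$ of layer $j$, put $x^*=x+3^{j+1}m_j$.

\begin{figure}[t]
\centering
\begin{tikzpicture}[x=0.47cm,y=0.47cm]
\draw (1,0)--(30,0);
\foreach \x in {1,...,30} \fill (\x,0) circle (1pt);
\foreach \x/\l in {3/1,6/1,9/2,12/1,15/1,18/2,21/1,24/1,27/3,30/1}{
  \fill (\x,0) circle (2.4pt);
  \node at (\x,-0.9) {\scriptsize $\x$};
  \node at (\x,-1.8) {\scriptsize $(\l)$};}
\draw (6,0) to[bend left=35] (21,0);
\draw (15,0) to[bend left=35] (30,0);
\end{tikzpicture}
\caption{The first $30$ vertices of $G_\m$ when $m_1=5$. The layers of the big vertices are in parentheses.}
\label{fig}
\end{figure}

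\begin{lemma}\label{props}
The following hold for all $h\in\N$.
\begin{enumerate}[{\rm (i)}]
\item\label{p-bip} Every edge of $G$ joins an odd vertex to an even vertex.
\item\label{p-small} A small vertex $x$ has no neighbors other than $x\pm1$, and it has at most one big neighbor.
\item\label{p-big} Two big vertices are adjacent if and only if they lie in the same cell and have different parities.
\item\label{p-far} An interval with at most $3^h$ elements contains at most one vertex of layer at least $h$.
\item\label{p-shift} If $x$ has layer less than $h$ and $y\equiv x\pmod{N_h}$, then $x$ and $y$ have the same layer and parity. If they are big, they also lie in the same cell.
\item\label{p-star} Every big vertex $x$ is adjacent to $x^*$. Every cell contains infinitely many vertices of each parity.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (\ref{p-bip})--(\ref{p-far}) follow from the definition, since the vertices of layer at least $h$ are the multiples of $3^h$. For (\ref{p-shift}), note that $N_h$ is divisible by $2$, by $3^h$, and by $m_j$ for all $j<h$. For (\ref{p-star}), the number $3^{j+1}m_j$ is odd and is divisible by $3^{j+1}$ and by $m_j$. So $x\mapsto x^*$ preserves the cell and changes the parity. Finally, every cell is nonempty by the Chinese remainder theorem.
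\end{proof}

We will assemble members of $\cG_\m$ from separate pieces. Let $I_1,\ldots,I_r\subseteq[1,B]$ be intervals, not necessarily distinct, all of whose elements have layer less than $h$. Their \emph{$h$-spread} is the set
\[X=\bigcup_{s=1}^r\,(I_s+2sBN_h).\]
The runs of $X$ are exactly these $r$ translates. By Lemma~\ref{props}(\ref{p-shift}), every translated vertex keeps its layer, its parity and its cell.

The next lemma says that an embedding cannot distort an interval whose big vertices have degree at least three.

\begin{lemma}\label{rigid}
Let $X\subseteq\N$, and let $\varphi$ be an embedding of $G[X]$ in $G$. Let $[a,b]\subseteq X$, where $a$ and $b$ are big, and suppose that every big vertex of $[a,b]$ has at least three neighbors in $X$. Then $\varphi$ maps the big vertices of $[a,b]$ to big vertices. Moreover, there is $\varepsilon\in\{-1,1\}$ such that $\varphi(x)=\varphi(a)+\varepsilon(x-a)$ for all $x\in[a,b]$.
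\end{lemma}

\begin{proof}
The first statement holds because small vertices have degree at most two.

Let $x$ and $x+3$ be big vertices of $[a,b]$. They are non-adjacent, since no $m_j$ divides $3$. Hence $\varphi(x),\varphi(x+1),\varphi(x+2),\varphi(x+3)$ form a path whose ends are big and non-adjacent. If its two middle vertices were big, then by Lemma~\ref{props}(\ref{p-big}) all four would lie in one cell. The ends would then be adjacent, since they have different parities. So one of the middle vertices is small, and by Lemma~\ref{props}(\ref{p-small}) so is the other.

Thus each of the three edges has a small end, and so it joins consecutive integers. It follows that $|\varphi(y+1)-\varphi(y)|=1$ whenever $a\leq y<b$. Since $\varphi$ is injective, all these differences have the same sign.
\end{proof}

Each of the next four sections proves one lemma about $\cG_\m$. We combine them in Section~\ref{sec:end}.

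\section{No infinite antichain of graphs}\label{sec:wqo}

Our first aim is the following.

\begin{lemma}\label{wqo}
The class $\cG_\m$ is wqo, and each of its proper hereditary subclasses has bounded clique-width.
\end{lemma}

We treat long and short runs separately, beginning with the long ones.

\begin{lemma}\label{long}
For every $H\in\cG_\m$, there is $L\in\N$ such that $H\leq G[I]$ for every interval $I$ with at least $L$ elements.
\end{lemma}

\begin{proof}
Choose $X$ and $h$ such that $H$ is isomorphic to $G[X]$ and $X\subseteq[1,3^h-1]$. Put $L=N_h+3^h$. One of the first $N_h$ elements of $I$ is a multiple $t$ of $N_h$, and then $X+t\subseteq I$. All vertices of $X$ have layer less than $h$. So by Lemma~\ref{props}(\ref{p-shift}), the map $x\mapsto x+t$ is an embedding of $G[X]$ in $G[I]$.
\end{proof}

For short runs, we use two classical facts.

\begin{theorem}[Higman \cite{Higman}]\label{higman}
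A finite product of wqos is wqo in the coordinatewise order. Also, if $Q$ is wqo, then so is the set of finite sequences over $Q$. Here $(q_1,\ldots,q_r)\leq(q'_1,\ldots,q'_{r'})$ means that there is a strictly increasing map $\sigma$ with $q_s\leq q'_{\sigma(s)}$ for all $s$.
\end{theorem}

Let $\cG^h_\m$ be the class of graphs isomorphic to $G[X]$ for some finite set $X$ whose runs all have at most $3^h$ elements.

\begin{lemma}\label{short}
For every $h\in\N$, the class $\cG_\m^h$ is wqo and has bounded clique-width.
\end{lemma}

\begin{proof}
Call a vertex or a cell \emph{deep} if its layer is at least $h$. By Lemma~\ref{props}(\ref{p-far}), each run under consideration contains at most one deep vertex.

The \emph{type} of a run $[a,b]$ is the pair $(a\bmod N_h,\ b-a)$. The set $\mathsf T$ of possible types is finite. The translation between two runs of the same type preserves parity and maps deep vertices to deep vertices. By Lemma~\ref{props}(\ref{p-shift}), it also preserves the layer of every other vertex, and its cell if it is big.

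Let $X$ be a finite set whose runs have at most $3^h$ elements, and let $C_1,\ldots,C_r$ be the deep cells that meet $X$. Let $u\in\N_0^{\mathsf T}$ record the number of runs of each type that contain no deep vertex. For $1\leq s\leq r$, let $v_s\in\N_0^{\mathsf T}$ record the number of runs of each type that meet $C_s$. By Theorem~\ref{higman}, the pairs $(u,(v_1,\ldots,v_r))$ range over a wqo. So it suffices to show that $G[X]\leq G[X']$ whenever the pair of $X$ is at most the pair of $X'$.

Use primes for the data of $X'$. We have $u\leq u'$, and there is an injection $\sigma$ with $v_s\leq v'_{\sigma(s)}$ for all $s$. Hence there is a type-preserving injection from the runs of $X$ to the runs of $X'$ that sends runs meeting $C_s$ to runs meeting $C'_{\sigma(s)}$. Let $\varphi\colon X\to X'$ translate each run onto its image.

The map $\varphi$ is injective and preserves parity. Distinct runs are sent to distinct runs, so $x$ and $y$ are consecutive if and only if $\varphi(x)$ and $\varphi(y)$ are. Also, $x$ and $y$ lie in a common cell if and only if $\varphi(x)$ and $\varphi(y)$ do. Indeed, $\varphi$ keeps small vertices small, fixes the cells that are not deep, and acts injectively on the deep cells. Therefore $\varphi$ is an embedding, and $\cG_\m^h$ is wqo.

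To bound the clique-width of $G[X]$, we use the following labels: $3^h$ temporary labels; an idle label; two labels for deep vertices, one for each parity; and two labels for each cell that is not deep, again one for each parity. Build each run as a path using the temporary labels. Then give its small vertices the idle label and its big vertices their designated labels. For each deep cell, take the disjoint union of the runs that meet it, join the two deep labels, and change both to the idle label. Finally, take the disjoint union of all these graphs and the remaining runs, and join the two labels of each cell that is not deep. This builds $G[X]$ with at most $3^h+3+2(m_1+\cdots+m_{h-1})$ labels.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{wqo}]
By Lemma~\ref{long}, for every $H\in\cG_\m$ there is $h$ such that all members of $\cG_\m$ in which $H$ does not embed belong to $\cG^h_\m$. Together with Lemma~\ref{short}, this proves the statement about proper subclasses.

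Now let $H_1,H_2,\ldots$ be a sequence in $\cG_\m$. If $H_1\leq H_j$ for some $j>1$, we are done. Otherwise $H_2,H_3,\ldots$ all lie in a single class $\cG^h_\m$, and Lemma~\ref{short} gives $i<j$ with $H_i\leq H_j$.
\end{proof}

\section{No better-quasi-ordering}\label{sec:bqo}

Here we answer Question~\ref{q:bqo}.

\begin{lemma}\label{notbqo}
There are hereditary subclasses $\cC_1,\cC_2,\ldots$ of $\cG_\m$ such that $\cC_i\nsubseteq\cC_j$ whenever $i\neq j$. Moreover, $\cG_\m$ is not bqo.
\end{lemma}

The class $\cC_j$ will consist of a fixed finite part together with arbitrarily many vertices from one cell of layer $j$. The finite part forces every embedding to remember the modulus $m_j$.

\begin{proof}
For $j\in\N$, put $a_j=3^j$ and $b_j=a_j+2\cdot3^{j+1}m_j$. These are two odd vertices in the same cell $C_j$ of layer $j$. Let $Z_j$ be the set of even vertices of $C_j$, which is infinite by Lemma~\ref{props}(\ref{p-star}). The same statement allows us to choose a finite set $F_j$ that contains $[a_j,b_j]$ and at least three neighbors of each big vertex of $[a_j,b_j]$. Let $\cC_j$ be the age of $G[F_j\cup Z_j]$.

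For $i\neq j$, choose $Z\subseteq Z_i$ with $|Z|=|F_j|+1$, and put $H_{i,j}=G[F_i\cup Z]$. Then $H_{i,j}\in\cC_i$. We claim that $H_{i,j}\notin\cC_j$.

Suppose that $\varphi$ is an embedding of $H_{i,j}$ in $G[F_j\cup Z_j]$. By Lemma~\ref{rigid}, the vertices $\varphi(a_i)$ and $\varphi(b_i)$ are big, and
\[|\varphi(b_i)-\varphi(a_i)|=b_i-a_i=2\cdot3^{i+1}m_i.\]
Since $|Z|>|F_j|$, some $z\in Z$ has $\varphi(z)\in Z_j$. The vertex $z$ is adjacent to both $a_i$ and $b_i$. So by Lemma~\ref{props}(\ref{p-big}), both $\varphi(a_i)$ and $\varphi(b_i)$ lie in $C_j$. Hence $m_j$ divides $2\cdot3^{i+1}m_i$, contrary to admissibility. This proves the claim, and with it the first statement.

For $i<j<k$, we have $H_{j,k}\in\cC_j$ and $H_{i,j}\notin\cC_j$. Since $\cC_j$ is hereditary, $H_{i,j}$ does not embed in $H_{j,k}$. Thus the array $(H_{i,j})_{i<j}$ violates \eqref{eq:bqo}.
\end{proof}

\section{No exponential bound on the profile}\label{sec:profile}

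The following bound will answer Question~\ref{q:profile} once the $m_j$ grow fast enough.

\begin{lemma}\label{profile}
Let $j,q,n\in\N$ with $3\leq q\leq m_j$ and $n\geq3^{j+2}q$. Then $\cG_\m$ contains at least $(q/108)^q$ pairwise non-isomorphic graphs on $n$ vertices.
\end{lemma}

We encode an arbitrary bipartite graph. Its vertices become cells of layers $j$ and $j+1$, and its edges become runs.

\begin{proof}
Fix vertices $\alpha_1,\ldots,\alpha_q,\beta_1,\ldots,\beta_q$. Let $\mathcal H$ be the set of all graphs on these vertices that have exactly $3q$ edges, each of the form $\alpha_r\beta_s$.

Let $H\in\mathcal H$. For each edge $e=\alpha_r\beta_s$ of $H$, use the Chinese remainder theorem to choose $t\in\N$ with
\[t\equiv3^{j+1}\pmod{2\cdot3^{j+2}},\qquad t\equiv r\pmod{m_{j+1}},\qquad t+3^j\equiv s\pmod{m_j},\]
and put $I_e=[t,t+3^j]$. The left end of $I_e$ is odd and has layer $j+1$. The right end is even and has layer $j$. All other elements have layer less than $j$.

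Form a list of intervals consisting of every $I_e$ and, for each big vertex $x$ of each $I_e$, two copies of the singleton $\{x^*\}$. Each $I_e$ has $3^j+1$ elements, of which $3^{j-1}+1$ are big. So the total size of the intervals in the list is
\[3q\bigl(3^j+1+2(3^{j-1}+1)\bigr)\leq3^{j+2}q\leq n.\]
Add copies of $\{1\}$ until the total size is $n$, and let $X_H$ be the $(j+2)$-spread of the list.

The set $X_H$ has $3q$ \emph{long} runs, each with $3^j+1$ elements, and all its other runs are singletons. Every big vertex of a long run has at least three neighbors in $X_H$: at least one in its run, and two singletons. Call the ends of the long runs \emph{terminals}.

We claim that two distinct terminals lie in the same cell if and only if they have a common neighbor in $X_H$. Terminals in the same cell have the same parity, so a singleton added for one of them is adjacent to both. Conversely, a common neighbor of two terminals is big by Lemma~\ref{props}(\ref{p-small}). So all three vertices lie in one cell, by Lemma~\ref{props}(\ref{p-big}). This proves the claim.

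Consider the graph whose vertices are the cells containing terminals, and which has one edge for each long run, joining the cells of its two ends. Since $q\leq m_j<m_{j+1}$, this graph is isomorphic to $H$ with its isolated vertices deleted.

Now let $H,H'\in\mathcal H$, and suppose that $\varphi$ is an isomorphism from $G[X_H]$ to $G[X_{H'}]$. By Lemma~\ref{rigid}, $\varphi$ maps each long run of $X_H$ onto an interval of the same size in $X_{H'}$, sending ends to ends. This interval must be a long run. So $\varphi$ gives a bijection between the long runs of the two sets, and between their terminals. By the claim, two terminals share a cell if and only if their images do. Hence $H$ and $H'$ are isomorphic after their isolated vertices are deleted. They have the same number of vertices, so they are isomorphic.

Finally, $|\mathcal H|=\binom{q^2}{3q}\geq(q/3)^{3q}$, and each isomorphism class has at most $(2q)!\leq(2q)^{2q}$ members in $\mathcal H$. So the graphs $G[X_H]$ fall into at least
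\[\frac{(q/3)^{3q}}{(2q)^{2q}}=\left(\frac{q}{108}\right)^q\]
isomorphism classes.
\end{proof}

\section{No efficient domination unless $\mathrm P=\mathrm{NP}$}\label{sec:np}

In this section, $\m$ is the sequence \eqref{eq:fermat} and $G=G_\m$.

\begin{lemma}\label{np}
\textsc{Dominating Set} is NP-complete on $\cG_\m$.
\end{lemma}

We reduce from \textsc{3-Dimensional Matching}, which is NP-complete \cite{Karp}. An instance consists of $q\in\N$ and a set $\cT\subseteq[1,q]^3$ of triples. Its \emph{elements} are the $3q$ pairs $(i,a)$ with $i\in\{0,1,2\}$ and $a\in[1,q]$. A triple $(a_0,a_1,a_2)$ \emph{covers} the three elements $(i,a_i)$. The question is whether some $q$ triples of $\cT$ cover all the elements.

Each triple will be represented by a run. The next lemma says that using big vertices of this run costs one extra vertex.

\begin{lemma}\label{cost}
Let $X\subseteq\N$ be finite, let $I=[t,t+3\ell]\subseteq X$ with $t$ big, and let $D$ be a dominating set of $G[X]$. Then $|D\cap I|\geq\ell$. If $D$ contains a big vertex of $I$, then $|D\cap I|\geq\ell+1$.
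\end{lemma}

\begin{proof}
For $0\leq s<\ell$, put $A_s=[t+3s,t+3s+2]$ and $B_s=[t+3s+1,t+3s+3]$. Each of these sets consists of a small vertex and all its neighbors, so it meets $D$. The sets $A_s$ are pairwise disjoint, which gives the first statement. If $t+3r\in D$, where $0\leq r\leq\ell$, then
\[A_0,\ldots,A_{r-1},\ \{t+3r\},\ B_r,\ldots,B_{\ell-1}\]
are $\ell+1$ pairwise disjoint subsets of $I$ that meet $D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{np}]
The problem is in NP. Given an instance $(q,\cT)$, let $j\in\N$ be least with $m_j>6q$. Put $h=j+3$, $\ell=2\cdot3^j$ and $(d_0,d_1,d_2)=(2,6,0)$. For an element $(i,a)$, let $C_{i,a}$ be the cell of layer $j+i$ with residue $3^j(6a+d_i)$ modulo $m_{j+i}$. These $3q$ cells are distinct.

For each triple $\tau=(a_0,a_1,a_2)\in\cT$, choose $t\in[1,N_h]$ with
\[t\equiv3^{j+2}\pmod{2\cdot3^{j+3}}\qquad\text{and}\qquad t\equiv6\cdot3^ja_i\pmod{m_{j+i}}\quad\text{for }i=0,1,2.\]
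Put $I_\tau=[t,t+3\ell]$. The vertices of $I_\tau$ of layer at least $j$ are $t+3^jd$ for $0\leq d\leq6$. Their layer is $j$ for $d\in\{1,2,4,5\}$, is $j+1$ for $d\in\{3,6\}$, and is $j+2$ for $d=0$. Call the three vertices $t+3^jd_i$ the \emph{landmarks} of $\tau$. They are all odd.

Suppose that $t+3^jd$ has layer $j+i$. It lies in $C_{i,a}$ if and only if $m_{j+i}$ divides $6(a_i-a)+(d-d_i)$. We have $|d-d_i|\leq3$, so this number has absolute value less than $6q<m_{j+i}$. It is therefore divisible by $m_{j+i}$ only when it is zero, that is, when $a=a_i$ and $d=d_i$. Thus:
\begin{equation}\label{eq:landmark}
I_\tau\cap C_{i,a}=\begin{cases}\{t+3^jd_i\}&\text{if $\tau$ covers $(i,a)$,}\\ \varnothing&\text{otherwise.}\end{cases}
\end{equation}

Let $X$ be the $h$-spread of the following intervals. We use the same names for their translates.
\begin{itemize}
\item The interval $I_\tau$, for each $\tau\in\cT$.
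\item A \emph{guard} $\{x^*,x^*+1\}$, for each $\tau\in\cT$ and each of the $\ell+1$ big vertices $x$ of $I_\tau$.
\item A \emph{target} $\{z_{i,a}\}$ for each element $(i,a)$, where $z_{i,a}\in[1,N_h]$ is an even vertex of $C_{i,a}$.
\end{itemize}
Put $K=(2\ell+1)|\cT|+q$.

This is a polynomial-time construction. Indeed, $m_{r+1}\leq m_r^4$ for all $r$, so $3^j\leq m_j\leq(6q)^4$. Also $m_1\cdots m_r\leq m_r^2$, so $N_h\leq54\,m_j^{33}$. All the intervals lie in $[1,4N_h]$ before they are spread, so every element of $X$ is bounded by a polynomial in $q$.

By \eqref{eq:landmark}, a guard meets $C_{i,a}$ only if it was added for a landmark, and then its big vertex is even. Hence the neighbors of $z_{i,a}$ in $X$ are exactly the landmarks in $C_{i,a}$, one for each triple that covers $(i,a)$. We show that $G[X]$ has a dominating set of size at most $K$ if and only if some $q$ triples cover all the elements.

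Suppose first that $\cT'\subseteq\cT$ is such a set of $q$ triples. Let $D$ consist of:
\begin{itemize}
\item the big vertex of every guard;
\item all $\ell+1$ big vertices of $I_\tau$, for each $\tau\in\cT'$; and
\item one vertex from each of the $\ell$ pairs of consecutive small vertices of $I_\tau$, for each $\tau\notin\cT'$.
\end{itemize}
Then $|D|=K$. The vertices of the first kind dominate the guards and all big vertices of the intervals $I_\tau$. Those of the second and third kinds dominate the small vertices of these intervals. The landmarks of the triples in $\cT'$ dominate the targets. So $D$ is dominating.

Conversely, let $D$ be a dominating set with $|D|\leq K$. The small vertex of a guard has no neighbor in $X$ outside that guard, so $D$ meets every guard. Let $\cT'$ be the set of triples $\tau$ such that $D$ contains a big vertex of $I_\tau$, and let $s$ be the number of targets that meet $D$. By Lemma~\ref{cost},
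\[K\geq|D|\geq(\ell+1)|\cT|+\ell|\cT|+|\cT'|+s,\]
so $|\cT'|+s\leq q$. Every target that does not meet $D$ is dominated by a landmark, so $\cT'$ covers all but at most $s$ elements. Hence $3q\leq3|\cT'|+s\leq3q-2s$. It follows that $s=0$ and $|\cT'|=q$, and that $\cT'$ covers all the elements.
\end{proof}

\section{Completing the proof}\label{sec:end}

For the statement about twin-width, we need one more published result.

\begin{theorem}[Bonnet, Ne\v{s}et\v{r}il, Ossona de Mendez, Siebertz, Thomass\'e \cite{BNOST}]\label{tww}
For every class of bounded twin-width, there is a constant $c$ such that the class contains at most $c^n$ pairwise non-isomorphic $n$-vertex graphs, for all $n\in\N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\m$ be the sequence \eqref{eq:fermat}, and let $\cG=\cG_\m$. The graph $G_\m$ is bipartite by Lemma~\ref{props}(\ref{p-bip}). Statements (\ref{main-wqo}) and (\ref{main-min}) are Lemma~\ref{wqo}, statement (\ref{main-bqo}) is Lemma~\ref{notbqo}, and statement (\ref{main-np}) is Lemma~\ref{np}.

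For (\ref{main-profile}), let $n$ be large, and let $j$ be least with $m_j\geq n$. Then $4^{j-1}<\log n$, and so $3^{j+2}<27(\log n)^\gamma$, where $\gamma=\log_43<4/5$. Put $q=\lfloor n/3^{j+2}\rfloor$. Since $n$ is large, we have
\[3\leq q\leq m_j,\qquad q\geq\frac{n}{28(\log n)^\gamma},\qquad\frac{q}{108}\geq\sqrt n.\]
By Lemma~\ref{profile}, the logarithm of the profile at $n$ is at least $n(\log n)^{1-\gamma}/56$. This exceeds $n(\log n)^{1/5}$ for large $n$. Theorem~\ref{tww} now shows that $\cG$ has unbounded twin-width.
\end{proof}

Lemmas~\ref{wqo} and~\ref{notbqo} place no upper bound on the numbers $m_j$. By letting them grow faster, we obtain the following.

\begin{theorem}\label{stronger}
Let $f\colon\N\to\N$ satisfy $\log f(n)=o(n\log n)$. There is a countable bipartite graph whose age is wqo, is not bqo, and has profile at least $f(n)$ for all large $n$.
\end{theorem}

\begin{proof}
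Choose primes $m_1<m_2<\cdots$ so large that, for every $j\in\N$,
\[m_j\geq(216\cdot3^{j+3})^2\qquad\text{and}\qquad f(n)\leq n^{n/(4\cdot3^{j+3})}\quad\text{for all }n\geq m_j.\]
This sequence $\m$ is admissible. By Lemmas~\ref{wqo} and~\ref{notbqo}, the class $\cG_\m$ is wqo and is not bqo.

Let $n>m_1$, let $j\geq2$ be least with $m_j\geq n$, and put $q=\lfloor n/3^{j+2}\rfloor$. Since $n>m_{j-1}$, we have
\[m_j\geq q\geq\frac{n}{2\cdot3^{j+2}}\geq108\sqrt n.\]
By Lemma~\ref{profile}, the profile at $n$ is at least $n^{q/2}\geq n^{n/(4\cdot3^{j+2})}\geq f(n)$.
\end{proof}

We leave two questions open. First, we do not know whether Theorem~\ref{stronger} is best possible, that is, whether every hereditary wqo class of graphs has profile $n^{o(n)}$. Second, our results say nothing about classes defined by finitely many forbidden induced subgraphs. For those, it is conjectured in \cite{LRZ} that wqo does imply bounded clique-width.

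\end{document}
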